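\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\Z^d}
\newcommand{\E}{\mathsf{E}}
\newcommand{\dbar}{\bar{d}}
\newcommand{\PM}{\mathcal{P}_{inv}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\La}{\Lambda}

\begin{document}

\title{Uniqueness and the Bernoulli property of translation-invariant random-cluster measures with $q\le 1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the random-cluster model on $\Zd$ with $0<q\le1$ has exactly one translation-invariant Gibbs measure, in every dimension and for every edge parameter, and that this measure is isomorphic to a Bernoulli shift.
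The same holds for the arboreal gas.
In particular, the measures on large tori converge.
Following a scheme used for determinantal processes, we show that every translation-invariant Gibbs measure is the $\dbar$-limit of one explicit sequence of finitely dependent processes.
A transport inequality, which comes from log-concavity, replaces the monotone couplings of that scheme.
The method also shows that the two-dimensional one-component plasma with $\beta\le2$ is isomorphic to a Poisson point process.
\end{abstract}

\section{Introduction and the main results}\label{s:1}

We study the uniqueness problem and the isomorphism problem for the random-cluster model on $\Zd$ with cluster weight $q<1$.

For $q\ge1$, the infinite-volume theory of this model rests on the FKG inequality.
That inequality fails for $q<1$, where open edges are expected to repel each other.
This range contains, as limits when $q\to0$, the uniform spanning tree and the arboreal gas, which is Bernoulli percolation conditioned to have no cycles.
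The spanning tree is determinantal and is well understood.
For the other measures, it has been a basic open question whether the parameters determine the infinite-volume state.
We answer this question for translation-invariant states.

We begin with the definitions.
Let $G=(V,E)$ be a finite graph, possibly with loops and multiple edges.
For $\omega\subset E$, let $k(\omega)$ be the number of components of $(V,\omega)$, and let
$\ell(\omega)=|\omega|-|V|+k(\omega)$ be its number of independent cycles.
For $y>0$ and $q\in[0,1]$, set
\begin{align}\label{:11}
\phi_G(\omega)=\frac{1}{Z_G}\,y^{|\omega|}q^{\ell(\omega)},
\end{align}
where $Z_G$ is the normalizing constant and $0^0=1$.
If $q>0$, this is the random-cluster measure with parameters $p$ and $q$, where $p/(1-p)=yq$.
If $q=0$, it is the arboreal gas with edge weight $y$.

We label the edge $\{z,z+e_i\}$ of $\Zd$ by $(z,i)$.
An edge configuration is then an element of $A^{\Zd}$ with $A=\{0,1\}^d$.
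For a finite set $\La\subset\Zd$, let $G_\La$ be the graph formed by the edges $(z,i)$ with $z\in\La$ and by their endpoints.
Let $\partial\La$ be the set of its vertices that are incident to an edge outside $G_\La$.
A boundary condition is an arbitrary partition $\xi$ of $\partial\La$.
We write $\phi_\La^\xi$ for the measure \eqref{:11} on the graph obtained from $G_\La$ by identifying the vertices in each block of $\xi$.
It is a probability measure on $A^\La$.
The free measure $\phi^0_\La$ corresponds to the partition into singletons.
Let $\CC_\La$ be the convex hull of the finitely many measures $\phi_\La^\xi$.

\begin{dfn}\label{d:11}
A probability measure $\mu$ on $A^{\Zd}$ is a Gibbs measure if its marginal $\mu|_\La$ belongs to $\CC_\La$ for every finite $\La\subset\Zd$.
\end{dfn}

This is a wide definition.
It covers the DLR measures and the limit measures of \cite[Chapter 4]{Gr}, as well as all limit points of the measures on tori; see Lemma~\ref{l:51}.

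For a finite set $A$, let $\PM(A)$ be the set of translation-invariant probability measures on $A^{\Zd}$.
We call $\mu\in\PM(A)$ Bernoulli if the shift action on $(A^{\Zd},\mu)$ is measure-theoretically isomorphic to the shift action on a product measure.
For probability measures $\rho,\rho'$ on $A^\La$ and for $\mu,\mu'\in\PM(A)$, set
\begin{align*}
W(\rho,\rho')=\min \E\big[\#\{z\in\La ; X_z\ne Y_z\}\big],\qquad
\dbar(\mu,\mu')=\min \mathsf{P}(X_0\ne Y_0).
\end{align*}
The first minimum is over all couplings $(X,Y)$ of $\rho$ and $\rho'$.
The second is over the translation-invariant couplings of $\mu$ and $\mu'$.
Let $\La_L=\{0,\ldots,L-1\}^d$.

Our main theorem is the following.

\begin{thm}\label{t:11}
Let $d\ge1$, $y>0$, and $q\in[0,1]$.
Then there is exactly one translation-invariant Gibbs measure $\mu_{y,q}$, and it is Bernoulli.
Moreover, the following hold.\\
\thetag{1} The measures \eqref{:11} on the tori $(\Z/L\Z)^d$ converge weakly to $\mu_{y,q}$ as $L\to\infty$.\\
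\thetag{2} Let $c_1=4d^2\log(1+y)+2d$. For every $L$ and every boundary condition $\xi$,
\begin{align*}
W\big(\phi^\xi_{\La_L},\mu_{y,q}|_{\La_L}\big)\le 2c_1L^{d-1/2}.
\end{align*}
\thetag{3} The tail $\sigma$-field of $\mu_{y,q}$ is trivial.\\
\thetag{4} If $y,y'>0$ and $q,q'\in(0,1]$, then
\begin{align*}
\dbar(\mu_{y,q},\mu_{y',q'})\le 6d\,\big(|\log(y/y')|+|\log(q/q')|\big).
\end{align*}
The same bound without the second term holds for $q=q'=0$.
\end{thm}

By \thetag{4}, there is no first-order phase transition for $q\le1$.
By \thetag{2}, every Gibbs measure can be coupled with $\mu_{y,q}$ so that they differ on a vanishing fraction of a large box.
In particular, $\mu_{y,q}$ is the only periodic Gibbs measure.
We do not prove that all Gibbs measures are translation-invariant, nor that the free measures converge at the center of the box.

For $q\ge1$, uniqueness holds for all but countably many $p$, and it fails at the transition point when $q$ is large \cite{Gr}.
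The Bernoulli property for $q\ge1$ was studied by H\"aggstr\"om, Jonasson, and Lyons \cite{HJL}.
For $q<1$, to our knowledge, uniqueness was known only for small and for large $p$, even among translation-invariant measures.
These results come from comparison with percolation \cite{Gr}, and their ranges were enlarged by Beffara, Faipeur, and Oke \cite{BFO}.
The arboreal gas does not percolate for $d=2$ \cite{BCHS}, and it does for $d\ge3$ and large $y$ \cite{BCH}.
Halberstam and Hutchcroft \cite{HH} studied the infinite trees of its translation-invariant Gibbs measures, and their partition boundary conditions are the model for Definition~\ref{d:11}.
In the absence of a uniqueness theorem, these works deal with subsequential limits.
Theorem~\ref{t:11} holds for all parameters, including any critical ones.
It does not use the negative correlation of edges conjectured in \cite{GW}.

Our method comes from the isomorphism theory of determinantal processes.
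Lyons and Steif \cite{LS} proved that stationary determinantal processes on $\Zd$ are Bernoulli by approximating them in $\dbar$ with finitely dependent ones.
Osada \cite{Os} carried this scheme to $\R^d$ through discrete representations and the theory of Ornstein and Weiss \cite{OW}.
We observe that the scheme also proves uniqueness, provided that the approximants do not depend on the Gibbs measure.
In \cite{LS,Os}, the $\dbar$ distance is controlled by monotone couplings.
We use a transport inequality instead.

The scheme also applies in the continuum.
Let $\Sigma_N\subset\R^2$ be the disk of area $N$ centered at the origin.
The two-dimensional one-component plasma is the probability measure on $\Sigma_N^N$ with density proportional to
\begin{align}\label{:12}
\prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^Ne^{-\beta\pi|x_i|^2/2}.
\end{align}
Let $\zeta_N=\sum_i\delta_{x_i}$.
The laws of $\zeta_N$ have limit points \cite{AS}, and these are translation-invariant \cite{Le}.

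\begin{thm}\label{t:12}
Let $0<\beta\le2$, and let $\mu$ be a weak limit point of the laws of $\zeta_N$.
Then the action of $\R^2$ on $\mu$ by translations is isomorphic to its action on a homogeneous Poisson point process.
\end{thm}

For $\beta\le2$, Boursier and Lebl\'e \cite{BL} recently proved the existence of the infinite-volume limit, together with concentration estimates and exponential decay of correlations.
Theorem~\ref{t:12} identifies the isomorphism class of the limit.
Its proof does not rely on \cite{BL}.

Several of our tools are known.
The log-concavity of \eqref{:11} for $q\le1$ is due to Anari, Liu, Oveis Gharan, and Vinzant \cite{ALOV} and to Br\"and\'en and Huh \cite{BH}.
Cryan, Guo, and Mousa \cite{CGM} derived entropy and concentration inequalities from log-concavity.
We claim no novelty for Section~\ref{s:3}, where we include proofs to obtain the form we need.
The link between concentration, $\dbar$, and the Bernoulli property goes back to Marton and Shields \cite{MS,Ma}.
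Chazottes and Redig \cite{CR} showed that Gaussian concentration implies uniqueness of translation-invariant Gibbs measures for summable interactions, a class that does not contain \eqref{:11}.
See also Austin \cite{Au} on the Bernoullicity of unique equilibrium measures.

The paper is organized as follows.
Section~\ref{s:2} recalls facts on $\dbar$ and on Bernoulli shifts.
Section~\ref{s:3} contains the concentration inequalities.
In Section~\ref{s:4}, we construct the finitely dependent approximants.
We prove Theorem~\ref{t:11} in Section~\ref{s:5} and Theorem~\ref{t:12} in Section~\ref{s:6}.

\section{Transport distances and the Bernoulli property}\label{s:2}

In this section, $A$ is any finite set.
Both $W$ and $\dbar$ are metrics, and $W$ is convex in each argument.
For $\mu,\mu'\in\PM(A)$,
\begin{align}\label{:21}
\dbar(\mu,\mu')\le\liminf_{n\to\infty}n^{-d}\,W(\mu|_{\La_n},\mu'|_{\La_n}).
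\end{align}
To see this, average an optimal coupling on $\La_n$ over its translates by the points of $-\La_n$, and take a limit point.

A measure in $\PM(A)$ is finitely dependent if, for some $r$, its restrictions to any two sets at distance at least $r$ are independent.
We quote four standard facts.
They are collected in this form in \cite{Os}.

\begin{lem}[\cite{OW,St}]\label{l:21}
\thetag{1} A finitely dependent element of $\PM(A)$ is Bernoulli.\\
\thetag{2} A $\dbar$-limit of Bernoulli elements of $\PM(A)$ is Bernoulli.\\
\thetag{3} Suppose that the $\sigma$-field of an ergodic $\Zd$-action is generated by an increasing sequence of invariant $\sigma$-fields, each of which defines a Bernoulli factor.
Then the action is Bernoulli.\\
\thetag{4} Suppose that the restriction of a measure-preserving $\R^d$-action to $\Zd$ is Bernoulli with infinite entropy.
Then the $\R^d$-action is isomorphic to that of a homogeneous Poisson point process.
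\end{lem}

We write $H(\rho|\nu)$ for the relative entropy.
We shall often use the inequality
\begin{align}\label{:22}
\E_\rho[g]\le H(\rho|\nu)+\log\E_\nu[e^g].
\end{align}
A function on $A^\La$ is $1$-Lipschitz if changing one coordinate changes its value by at most $1$.

\begin{lem}[cf.\ \cite{BG}]\label{l:22}
Let $\nu$ be a probability measure on $A^\La$, and let $\lambda,K>0$.
Assume that $\log\E_\nu[e^{\lambda(F-\E_\nu F)}]\le3\lambda^2K$ for every $1$-Lipschitz $F$.
Then, for every probability measure $\rho$ on $A^\La$,
\begin{align*}
W(\rho,\nu)\le \lambda^{-1}H(\rho|\nu)+3\lambda K.
\end{align*}
\end{lem}
\begin{proof}
By Kantorovich duality, $W(\rho,\nu)=\E_\rho F-\E_\nu F$ for some $1$-Lipschitz $F$.
Apply \eqref{:22} to $g=\lambda(F-\E_\nu F)$.
\end{proof}

\section{Concentration inequalities}\label{s:3}

In this section, we prove a concentration inequality for exchangeable particles.
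We then apply it to the measure \eqref{:11}.

Let $S$ be a finite set, and let $\sigma$ be a symmetric probability measure on $S^2$.
We call $\sigma$ hyperbolic if
\begin{align*}
\E_\sigma[g(x_1)g(x_2)]\le\E_\sigma[g(x_1)]^2\quad\text{for all }g:S\to\R.
\end{align*}
We call $\sigma$ irreducible if the pairs $\{a,b\}$ with $\sigma(a,b)>0$ form a connected graph on the support of its marginal.

\begin{lem}\label{l:31}
If the form $B(g,h)=\E_\sigma[g(x_1)h(x_2)]$ is negative semidefinite on a hyperplane of $\R^S$, then $\sigma$ is hyperbolic.
\end{lem}
\begin{proof}
Let $g_0=g-\E_\sigma[g(x_1)]$.
Then $B(g_0,1)=0$ and $B(1,1)=1$.
If $B(g_0,g_0)>0$, then $B$ is positive definite on the plane spanned by $1$ and $g_0$.
This is impossible, because that plane meets the hyperplane nontrivially.
Hence $B(g,g)=\E_\sigma[g(x_1)]^2+B(g_0,g_0)\le\E_\sigma[g(x_1)]^2$.
\end{proof}

Let $N\ge2$, and let $\pi$ be a permutation-invariant probability measure on $S^N$.
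Let $0\le j\le N-2$, and let $u\in S^j$ have positive probability.
We denote by $\pi^u$ the conditional law of $(x_{j+1},x_{j+2})$ given $(x_1,\ldots,x_j)=u$.
We assume:
\begin{align}
&\text{Every $\pi^u$ is irreducible.}\label{:31}\\
&\text{Every $\pi^u$ with $u\in S^{N-2}$ is hyperbolic.}\label{:32}
\end{align}

\begin{lem}[cf.\ \cite{Op,ALOV}]\label{l:32}
Under \eqref{:31} and \eqref{:32}, every $\pi^u$ is hyperbolic.
\end{lem}
\begin{proof}
We use downward induction on the length $j$ of $u$.
Let $j\le N-3$, and take all expectations conditionally on $u$.
The Markov operator $Tg(a)=\E[g(x_{j+2})\mid x_{j+1}=a]$ is self-adjoint on $L^2$ of the marginal of $\pi^u$.
By exchangeability and the induction hypothesis for the measures $\pi^{(u,a)}$,
\begin{align*}
\langle g,Tg\rangle=\E\big[\E[g(x_{j+2})g(x_{j+3})\mid x_{j+1}]\big]\le\E\big[Tg(x_{j+1})^2\big]=\langle g,T^2g\rangle.
\end{align*}
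Hence $T$ has no eigenvalue in $(0,1)$.
Its largest eigenvalue is $1$, which is simple by \eqref{:31}.
Therefore $T$ is negative semidefinite on the orthogonal complement of the constants.
This is the claim.
\end{proof}

We write $\pi_j$ for the law of the first $j$ coordinates under $\pi$, and similarly for other measures.

\begin{lem}[cf.\ \cite{CGM}]\label{l:33}
Assume \eqref{:31} and \eqref{:32}.
Let $\nu\ll\pi$ be a permutation-invariant probability measure, and set $D_j=H(\nu_j|\pi_j)$.
Then
\begin{align}\label{:33}
D_1\le D_N/N\le D_N-D_{N-1}.
\end{align}
\end{lem}
\begin{proof}
Let $\sigma$ be hyperbolic, let $\tau\ll\sigma$ be a symmetric probability measure, and set $g=d\tau_1/d\sigma_1$.
By \eqref{:22},
\begin{align*}
H(\tau|\sigma)\ge\E_\tau\big[\log (g(x_1)g(x_2))\big]-\log\E_\sigma[g(x_1)g(x_2)]\ge2H(\tau_1|\sigma_1).
\end{align*}
By Lemma~\ref{l:32}, we may take $\sigma=\pi^u$ and $\tau=\nu^u$.
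Averaging over $u$ with respect to $\nu_j$ and using the chain rule, we obtain $D_{j+2}-D_j\ge2(D_{j+1}-D_j)$.
Thus $j\mapsto D_j$ is convex.
Because $D_0=0$, this implies \eqref{:33}.
\end{proof}

\begin{prop}\label{l:34}
Assume \eqref{:31} and \eqref{:32}.\\
\thetag{1} For every $g:S\to\R$,
\begin{align*}
\log\E_\pi\big[e^{\sum_ig(x_i)}\big]\le\E_\pi\Big[\sum_i(e^{g(x_i)}-1)\Big].
\end{align*}
\thetag{2} Let $S_0\subset S$ and $n=\#\{i;x_i\in S_0\}$.
Let $F$ be a symmetric function on $S^N$.
Suppose that there is a function $F^-$ on $S^{N-1}$ with
$|F(x)-F^-(x_1,\ldots,x_{N-1})|\le1_{S_0}(x_N)$ for all $x$.
Then
\begin{align*}
\log\E_\pi\big[e^{\lambda(F-\E_\pi F)}\big]\le3\lambda^2\,\E_\pi[n]\quad\text{for }|\lambda|\le1/2.
\end{align*}
\end{prop}
\begin{proof}
For \thetag{1}, let $\nu$ be proportional to $e^{\sum_i g(x_i)}\pi$.
The left-hand side equals $N\E_{\nu_1}[g]-D_N$.
By \eqref{:33} and \eqref{:22}, this is at most
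\begin{align*}
N(\E_{\nu_1}[g]-D_1)\le N\log\E_{\pi_1}[e^g]\le N\E_{\pi_1}[e^g-1].
\end{align*}

For \thetag{2}, we use the entropy method \cite{BLM}.
We may assume $\lambda>0$.
Set $f=e^{\lambda F}$, $c=e^{\lambda F^-}$, $\Delta=F-F^-$, and $\bar f=\E_\pi[f\mid x_1,\ldots,x_{N-1}]$.
Let $\nu$ be proportional to $f\pi$.
Then $\E_\nu[c/\bar f]=\E_\pi[c]/\E_\pi[f]=\E_\nu[e^{-\lambda\Delta}]$.
Using $\log t\le t-1$, and $e^{-t}-1+t\le t^2$ for $|t|\le1$, we obtain
\begin{align*}
D_N-D_{N-1}&=\E_\nu[\log(f/c)]+\E_\nu[\log(c/\bar f)]\\
&\le\E_\nu[\lambda\Delta+e^{-\lambda\Delta}-1]\le\lambda^2\,\nu(x_N\in S_0).
\end{align*}
Hence $D_N\le\lambda^2\E_\nu[n]$ by \eqref{:33}.
From \eqref{:22} and \thetag{1}, we have $\E_\nu[n]\le D_N+(e-1)\E_\pi[n]$.
Because $\lambda\le1/2$, it follows that $D_N\le3\lambda^2\E_\pi[n]$.
Finally, let $\psi(\lambda)=\log\E_\pi[e^{\lambda(F-\E_\pi F)}]$.
Then $D_N=\lambda^2(\psi(\lambda)/\lambda)'$, and $\psi(\lambda)/\lambda\to0$ as $\lambda\to0$.
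Integration gives the claim.
\end{proof}

We now return to \eqref{:11}.
The computation below is that of \cite{ALOV,BH}.

\begin{prop}\label{l:35}
Let $G=(V,E)$ be a finite graph, $y>0$, and $q\in[0,1]$.
Suppose that $|F(\omega)-F(\omega\setminus\{e\})|\le1$ for all $e\in\omega\subset E$.
Then, under $\phi_G$,
\begin{align*}
\log\E\big[e^{\lambda(F-\E F)}\big]\le3\lambda^2|E|\quad\text{for }|\lambda|\le1/2.
\end{align*}
In particular, $\mathrm{Var}(F)\le6|E|$.
\end{prop}
\begin{proof}
Let $N=|E|+2$ and $S=E\cup\{*\}$.
For a sequence $x$ in $S$, let $\omega(x)$ be the set of edges that occur in it.
For $x\in S^N$, set
\begin{align*}
\pi(x)=\phi_G(\omega(x))\,\frac{(N-|\omega(x)|)!}{N!}
\end{align*}
if no edge is repeated in $x$, and $\pi(x)=0$ otherwise.
Then $\pi$ is permutation-invariant, and $\omega(x)$ has law $\phi_G$.
Replacing an entry by $*$ preserves positivity of $\pi$.
Hence every point in the support of the marginal of $\pi^u$ is adjacent to $*$, and \eqref{:31} holds.

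We next verify \eqref{:32}.
Let $u\in S^{N-2}$ have positive probability, let $\omega=\omega(u)$, and let $j=|E|-|\omega|$ be the number of entries $*$ in $u$.
Write $w(\omega)=y^{|\omega|}q^{\ell(\omega)}$ and $E'=\{e\notin\omega;w(\omega+e)>0\}$, where $\omega+e=\omega\cup\{e\}$.
Then $\pi^u$ is proportional to the symmetric kernel $\kappa$ on $E'\cup\{*\}$ given by
\begin{align*}
&\kappa(*,*)=(j+2)!\,w(\omega),&&\kappa(*,e)=(j+1)!\,w(\omega+e),\\
&\kappa(e,e)=0,&&\kappa(e,f)=j!\,w(\omega+e+f)\quad(e\ne f).
\end{align*}
Declare $e,f\in E'$ equivalent if $e=f$, or if they join the same two distinct components of $\omega$.
For $e\ne f$, the ratio
\begin{align*}
\frac{w(\omega+e+f)\,w(\omega)}{w(\omega+e)\,w(\omega+f)}
\end{align*}
equals $q$ if $e$ and $f$ are equivalent, and equals $1$ otherwise.

For a function $g$ on $S$, set $t_e=g(e)w(\omega+e)/w(\omega)$ and $t=\sum_{e\in E'}t_e$.
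On the hyperplane $g(*)=-t/(j+2)$, we have
\begin{align*}
\frac{1}{j!\,w(\omega)}\sum_{a,b}\kappa(a,b)g(a)g(b)
&=-\frac{j+1}{j+2}\,t^2+t^2-q\sum_{e}t_e^2-(1-q)\sum_C\Big(\sum_{e\in C}t_e\Big)^2\\
&=\frac{t^2}{j+2}-q\sum_{e}t_e^2-(1-q)\sum_C\Big(\sum_{e\in C}t_e\Big)^2,
\end{align*}
where $C$ runs over the equivalence classes.
Because $|E'|\le j$, the Cauchy--Schwarz inequality shows that the sum over $e$ and the sum over $C$ are each at least $t^2/(j+2)$.
As $q\in[0,1]$, the right-hand side is nonpositive.
Lemma~\ref{l:31} now gives \eqref{:32}.

We apply Proposition~\ref{l:34}~\thetag{2} with $S_0=E$ to the functions $F(\omega(x))$ and $F(\omega(x_1,\ldots,x_{N-1}))$.
Because $n\le|E|$ almost surely, the first claim follows.
Letting $\lambda\to0$ gives the variance bound.
\end{proof}

\section{Approximations by finitely dependent processes}\label{s:4}

In this section, we associate a finitely dependent process with any probability measure $\nu$ on $A^{\La_L}$, where $A$ is a finite set.
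We then estimate its $\dbar$ distance from a given process.

Let $M=L^2$, and let $U=(U_z)_{z\in\Zd}$ be independent and uniform on $[0,1]$.
For $x\in\Zd$, let $s(x)$ be the point of $x+[-M,M]^d$ at which $U$ is smallest.
We call $z+\La_L$ a tile if $s$ is constant on it and $z-s(z)\in L\Zd$.
Two tiles that meet belong to the same translate of the grid $L\Zd$, so they coincide.

We fill the tiles with independent samples of $\nu$, and we put a fixed symbol at every other site.
Let $\nu^*\in\PM(A)$ be the law of the resulting configuration.

\begin{lem}\label{l:41}
The measure $\nu^*$ is finitely dependent.
Each site belongs to a tile with probability at least $1-2d/L$.
\end{lem}
\begin{proof}
Attach an independent sample of $\nu$ to every $z\in\Zd$, and use it if $z+\La_L$ is a tile.
The symbol at $x$ is then a function of the independent variables attached to $x+[-M-L,M+L]^d$.
This proves the first claim.

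Suppose that the minimum of $U$ over this cube is attained in the smaller cube $x+[-M+L,M-L]^d$.
Then $s$ is constant on $x+[-L,L]^d$, and so $x$ belongs to a tile.
This event has probability
\begin{align*}
\Big(\frac{2M-2L+1}{2M+2L+1}\Big)^d\ge1-\frac{2d}{L}.&\qedhere
\end{align*}
\end{proof}

Let $X$ have law $\mu\in\PM(A)$, and let $B_1,\ldots,B_k$ be disjoint translates of $\La_L$.
We denote by $\rho_j$ the conditional law of $X|_{B_j}$ given $X|_{B_1\cup\cdots\cup B_{j-1}}$.
We regard it as a random probability measure on $A^{\La_L}$.

\begin{prop}\label{l:42}
Let $\epsilon\ge0$.
Suppose that, for every finite sequence of disjoint translates $B_1,\ldots,B_k$ of $\La_L$,
\begin{align}\label{:41}
\sum_{j=1}^k\E[W(\rho_j,\nu)]\le\epsilon kL^d.
\end{align}
Then $\dbar(\mu,\nu^*)\le\epsilon+2d/L$.
\end{prop}
\begin{proof}
Fix $n$ and condition on $U$.
Let $B_1,\ldots,B_k$ be the tiles contained in $\La_n$.
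We construct $(X,Y)$ on these tiles one after another.
Given the values on the earlier tiles, we sample $(X|_{B_j},Y|_{B_j})$ from an optimal coupling of $\rho_j$ and $\nu$.
On the union of the tiles, $X$ then has the marginal law of $\mu$, and $Y$ consists of independent samples of $\nu$.
We extend $X$ to $\La_n$ according to $\mu$, and we extend $Y$ according to the conditional law of $\nu^*$ given $U$.
After averaging over $U$, this is a coupling of $\mu|_{\La_n}$ and $\nu^*|_{\La_n}$.

By \eqref{:41}, the expected number of disagreements on $B_1\cup\cdots\cup B_k$ is at most $\epsilon n^d$.
Any other site of $\La_n$ either belongs to no tile or lies within distance $L$ of the complement of $\La_n$.
By Lemma~\ref{l:41},
\begin{align*}
W(\mu|_{\La_n},\nu^*|_{\La_n})\le(\epsilon+2d/L)\,n^d+2dLn^{d-1}.
\end{align*}
Combining this with \eqref{:21} proves the claim.
\end{proof}

\section{Proof of Theorem~\ref{t:11}}\label{s:5}

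Throughout this section, $A=\{0,1\}^d$, $y>0$, and $q\in[0,1]$.
We first record the spatial Markov property.

\begin{lem}\label{l:51}
\thetag{1} Let $\La$ and $\La'$ be disjoint finite sets, and let the law of $X|_{\La\cup\La'}$ belong to $\CC_{\La\cup\La'}$.
Then the conditional law of $X|_\La$ given $X|_{\La'}$ belongs to $\CC_\La$.\\
\thetag{2} Every weak limit of measures $\phi^{\xi_n}_{\La^{n}}$ with $\La^{n}\uparrow\Zd$ is a Gibbs measure.\\
\thetag{3} Every weak limit point of the measures \eqref{:11} on the tori $(\Z/L\Z)^d$, as $L\to\infty$, is a translation-invariant Gibbs measure.
\end{lem}
\begin{proof}
For disjoint edge sets $\omega_1,\omega_2$ of a finite graph $G$,
\begin{align*}
\ell_G(\omega_1\cup\omega_2)=\ell_G(\omega_2)+\ell_{G/\omega_2}(\omega_1),
\end{align*}
where $G/\omega_2$ is obtained by contracting $\omega_2$.
Suppose that $G$ is obtained from $G_\La$ by adding vertices and edges and by making identifications, in such a way that the vertices of $G_\La$ outside $\partial\La$ are not affected.
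The identity above shows that, under $\phi_G$, the conditional law on $G_\La$ given the other edges is some $\phi_\La^\xi$.

This applies to $G_{\La\cup\La'}$ with any boundary condition.
It also applies to a torus of sufficiently large side.
Because $\CC_\La$ is convex and closed, the three claims follow.
In \thetag{3}, translation invariance is inherited from the tori.
\end{proof}

The next lemma takes the place of the monotone couplings in \cite{LS,Os}.

\begin{lem}\label{l:52}
For every $\rho\in\CC_{\La_L}$, we have $W(\rho,\phi^0_{\La_L})\le c_1L^{d-1/2}$.
\end{lem}
\begin{proof}
By convexity, it suffices to treat $\rho=\phi^\xi_{\La_L}$.
We write $\ell^\xi,Z^\xi$ and $\ell^0,Z^0$ for the cycle numbers and the normalizing constants of the two measures.

Let $E_\partial$ be the set of edges of $G_{\La_L}$ incident to $\partial\La_L$.
If $(z,i)\in E_\partial$, then some coordinate of $z$ equals $0$ or $L-1$.
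Hence $m=|E_\partial|\le2d^2L^{d-1}$.
We have $\ell^\xi(\omega)\ge\ell^0(\omega)$, with equality if $\omega\cap E_\partial=\emptyset$.
Moreover, $\ell^0$ is increasing in $\omega$.
Because $q\le1$, we obtain
\begin{align*}
Z^0\le(1+y)^m\sum_{\omega\cap E_\partial=\emptyset}y^{|\omega|}q^{\ell^0(\omega)}\le(1+y)^mZ^\xi,
\end{align*}
and therefore $\phi_{\La_L}^\xi\le(1+y)^m\phi_{\La_L}^0$.
Thus
\begin{align*}
H(\phi_{\La_L}^\xi|\phi_{\La_L}^0)\le2d^2L^{d-1}\log(1+y).
\end{align*}

A $1$-Lipschitz function on $A^{\La_L}$ satisfies the hypothesis of Proposition~\ref{l:35}.
Hence Lemma~\ref{l:22} applies to $\nu=\phi^0_{\La_L}$ with $K=dL^d$ and $\lambda=1/(2\sqrt L)$.
It gives
\begin{align*}
W(\phi_{\La_L}^\xi,\phi_{\La_L}^0)\le\big(4d^2\log(1+y)+\tfrac32d\big)L^{d-1/2}\le c_1L^{d-1/2}.&\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{l:53}
For every translation-invariant Gibbs measure $\mu$ and every $L$,
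\begin{align*}
\dbar\big(\mu,(\phi^0_{\La_L})^*\big)\le c_1L^{-1/2}+2d/L.
\end{align*}
\end{prop}
\begin{proof}
By Lemma~\ref{l:51}~\thetag{1}, each $\rho_j$ in Section~\ref{s:4} belongs to $\CC_{\La_L}$.
By Lemma~\ref{l:52}, \eqref{:41} holds with $\nu=\phi^0_{\La_L}$ and $\epsilon=c_1L^{-1/2}$.
The claim follows from Proposition~\ref{l:42}.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{t:11}]
A translation-invariant Gibbs measure exists by compactness and Lemma~\ref{l:51}~\thetag{3}.
By Proposition~\ref{l:53}, every such measure is the $\dbar$-limit of the same sequence $(\phi^0_{\La_L})^*$.
Because $\dbar$ is a metric, there is only one; call it $\mu=\mu_{y,q}$.
From Lemma~\ref{l:41} and Lemma~\ref{l:21}~\thetag{1}--\thetag{2}, $\mu$ is Bernoulli.

Claim \thetag{1} follows from uniqueness and Lemma~\ref{l:51}~\thetag{3}.
Because $\mu|_{\La_L}\in\CC_{\La_L}$, Lemma~\ref{l:52} and the triangle inequality give
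\begin{align}\label{:51}
W(\rho,\mu|_{\La_L})\le2c_1L^{d-1/2}\quad\text{for all }\rho\in\CC_{\La_L}.
\end{align}
This contains \thetag{2}.

To prove \thetag{3}, let $\mathcal{T}$ be the tail $\sigma$-field.
By Lemma~\ref{l:51}~\thetag{1} and martingale convergence, the conditional law of $X|_{\La_L}$ given the configuration outside $\La_L$ belongs to $\CC_{\La_L}$ almost surely.
By convexity, so does its conditional law given $\mathcal{T}$.
Let $f$ depend only on the sites of a finite set $R$, with $|f|\le1$, and let $f_x$ be its translate depending on $R+x$.
Each site belongs to at most $|R|$ of the sets $R+x$.
Hence \eqref{:51} yields
\begin{align*}
\sum_{x;\,R+x\subset\La_L}\big|\E_\mu[f_x\mid\mathcal{T}]-\E_\mu[f]\big|\le4|R|c_1L^{d-1/2}\quad\text{a.s.}
\end{align*}
Both $\mu$ and $\mathcal{T}$ are translation-invariant, so all the terms have the same expectation.
There are $(1+o(1))L^d$ terms.
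Letting $L\to\infty$, we obtain $\E_\mu[f\mid\mathcal{T}]=\E_\mu[f]$ for every local $f$.
Hence $\mathcal{T}$ is trivial.

To prove \thetag{4}, set $a=\log(y'/y)$ and $b=\log(q'/q)$, with $b=0$ if $q=q'=0$.
For $s\in[0,1]$, let $\nu_s$ be the free measure on $\La_L$ with parameters $ye^{sa}$ and $qe^{sb}\le1$.
Then $\nu_s$ is proportional to $e^{sJ}\nu_0$, where $J(\omega)=a|\omega|+b\ell(\omega)$.
Removing an edge changes $J$ by at most $|a|+|b|$.
For $1$-Lipschitz $F$, the variance bound in Proposition~\ref{l:35} and the Cauchy--Schwarz inequality give
\begin{align*}
\Big|\frac{d}{ds}\E_{\nu_s}[F]\Big|=|\mathrm{Cov}_{\nu_s}(F,J)|\le6dL^d(|a|+|b|).
\end{align*}
By Kantorovich duality, $W(\nu_0,\nu_1)\le6dL^d(|a|+|b|)$.
By Lemma~\ref{l:52}, $\nu_0$ and $\nu_1$ are within distance $o(L^d)$ of $\mu_{y,q}|_{\La_L}$ and $\mu_{y',q'}|_{\La_L}$, respectively.
From this and \eqref{:21}, we obtain \thetag{4}.
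\end{proof}

\section{Proof of Theorem~\ref{t:12}}\label{s:6}

In this section, $d=2$ and $0<\beta\le2$.
Let $\mu$ be as in Theorem~\ref{t:12}, and let $\zeta$ have law $\mu$.
We quote the local laws of Armstrong and Serfaty and the invariance theorem of Lebl\'e in the following weak form.

\begin{lem}[\cite{AS,Le}]\label{l:61}
For every bounded Borel set $D$, $\sup_N\E[\zeta_N(D)^2]<\infty$.
The point process $\mu$ is translation-invariant and has intensity one.
\end{lem}

As in \cite{Os}, we pass to lattice processes.
For $n\ge1$, divide each square $z+[0,1)^2$, $z\in\Z^2$, into $4^n$ half-open dyadic squares $Q$.
Set $Y^n_z=(\min\{\zeta(Q),n\})_Q$.
This variable takes values in a finite set $A_n$.
Let $\mu^n\in\PM(A_n)$ be the law of $Y^n$.

\begin{lem}\label{l:62}
\thetag{1} For every $1$-Lipschitz $F$ on $A_n^{\La_L}$ and $|\lambda|\le1/2$,
\begin{align*}
\log\E_{\mu^n}\big[e^{\lambda(F-\E_{\mu^n}F)}\big]\le3\lambda^2L^2.
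\end{align*}
\thetag{2} If $D$ is a union of $k$ dyadic squares of area $4^{-n}$, then $\E[4^{n\zeta(D)}]\le e^k$.
\end{lem}
\begin{proof}
Fix $N\ge2$.
For $\eta>0$, let $S=\eta\Z^2\cap\Sigma_N$.
Let $\pi$ be the probability measure on $S^N$ proportional to \eqref{:12}, with each $|x_i-x_j|^\beta$ replaced by $\eta+|x_i-x_j|^\beta$.
It has full support, so \eqref{:31} holds.
For $u\in S^{N-2}$, $\pi^u(a,b)$ has the form $v(a)v(b)(\eta+|a-b|^\beta)$ with $v>0$.
By Schoenberg's theorem \cite{Sc}, $\sum_{a,b}t_at_b|a-b|^\beta\le0$ whenever $\sum_at_a=0$ and $0<\beta\le2$.
Thus Lemma~\ref{l:31} applies with the hyperplane $\sum_av(a)g(a)=0$, and \eqref{:32} holds.

Removing a particle changes at most one of the variables $Y_z^n$ with $z\in\La_L$.
It changes none if the particle lies outside $[0,L)^2$.
We apply Proposition~\ref{l:34}~\thetag{2} with $S_0=S\cap[0,L)^2$, and Proposition~\ref{l:34}~\thetag{1} with $g=(n\log4)1_D$.
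We let $\eta\to0$, so that $\pi$ converges weakly to the plasma.
Then we let $N\to\infty$ along the subsequence defining $\mu$.

In both limits, the boundaries of the dyadic squares almost surely carry no particle.
Hence the counts converge jointly in law.
Their means converge by boundedness in the first limit and by Lemma~\ref{l:61} in the second.
This proves \thetag{1}.
By Fatou's lemma, we also obtain $\log\E[4^{n\zeta(D)}]\le(4^n-1)k4^{-n}\le k$.
\end{proof}

\begin{lem}\label{l:63}
Each $\mu^n$ is Bernoulli.
Its entropy $h_n$ tends to infinity as $n\to\infty$.
\end{lem}
\begin{proof}
Let $\mathsf{H}(\La)$ be the Shannon entropy of $Y^n|_\La$.
We have $\mathsf{H}(\La_L)=(h_n+\delta_L)L^2$ with $\delta_L\to0$.
The chain rule in the lexicographic order shows that $\mathsf{H}(\La)\ge h_n|\La|$ for every finite $\La$.
Take $\nu=\mu^n|_{\La_L}$.
In the notation of Section~\ref{s:4},
\begin{align*}
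\sum_{j=1}^k\E[H(\rho_j|\nu)]=k\mathsf{H}(\La_L)-\mathsf{H}(B_1\cup\cdots\cup B_k)\le k\delta_LL^2.
\end{align*}
By Lemmas~\ref{l:62}~\thetag{1} and~\ref{l:22}, \eqref{:41} holds with $\epsilon=\delta_L/\lambda+3\lambda$ for any $\lambda\in(0,1/2]$.
Proposition~\ref{l:42} gives
\begin{align*}
\dbar(\mu^n,\nu^*)\le\delta_L/\lambda+3\lambda+4/L.
\end{align*}
We let $L\to\infty$ and then $\lambda\to0$.
From Lemma~\ref{l:41} and Lemma~\ref{l:21}~\thetag{1}--\thetag{2}, $\mu^n$ is Bernoulli.

Consider a value of $Y^n|_{\La_L}$ in which exactly $k$ dyadic squares are occupied.
By Lemma~\ref{l:62}~\thetag{2} and Markov's inequality, its probability is at most $(e4^{-n})^k$.
The expected number of occupied squares is at least $c_2L^2$, where $c_2=\mu(\zeta([0,1)^2)\ge1)>0$.
Hence $h_n\ge c_2(n\log4-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:12}]
Each $Y^n$ is a function of $Y^{n+1}$, and together they determine $\zeta$.
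Thus the $\sigma$-fields $\sigma[Y^n]$ are $\Z^2$-invariant, increase with $n$, and generate the Borel $\sigma$-field.
By Lemma~\ref{l:63}, the conditional probability of a $\Z^2$-invariant event given $Y^n$ is constant.
By martingale convergence, the $\Z^2$-action on $\mu$ is therefore ergodic.
From Lemma~\ref{l:63} and Lemma~\ref{l:21}~\thetag{3}, it is Bernoulli with infinite entropy.
Lemma~\ref{l:21}~\thetag{4} completes the proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ALOV} N.~Anari, K.~Liu, S.~Oveis Gharan, and C.~Vinzant, Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid, Ann. of Math. 199 (2024).

\bibitem{AS} S.~Armstrong and S.~Serfaty, Local laws and rigidity for Coulomb gases at any temperature, Ann. Probab. 49 (2021).

\bibitem{Au} T.~Austin, Bernoullicity of unique equilibrium measures and differentiability of the pressure, arXiv:2611.37709.

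\bibitem{BCH} R.~Bauerschmidt, N.~Crawford, and T.~Helmuth, Percolation transition for random forests in $d\ge3$, Invent. Math. 237 (2024).

\bibitem{BCHS} R.~Bauerschmidt, N.~Crawford, T.~Helmuth, and A.~Swan, Random spanning forests and hyperbolic symmetry, Comm. Math. Phys. 381 (2021).

\bibitem{BFO} V.~Beffara, C.~Faipeur, and T.~Oke, A new bound for the critical point of the FK model for $q<1$, preprint (2025).

\bibitem{BG} S.~G.~Bobkov and F.~G\"otze, Exponential integrability and transportation cost related to logarithmic Sobolev inequalities, J. Funct. Anal. 163 (1999).

\bibitem{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart, Concentration Inequalities, Oxford University Press, 2013.

\bibitem{BL} J.~Boursier and T.~Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.

\bibitem{BH} P.~Br\"and\'en and J.~Huh, Lorentzian polynomials, Ann. of Math. 192 (2020).

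\bibitem{CR} J.-R.~Chazottes and F.~Redig, Relative entropy, Gaussian concentration and uniqueness of equilibrium states, Entropy 24 (2022).

\bibitem{CGM} M.~Cryan, H.~Guo, and G.~Mousa, Modified log-Sobolev inequalities for strongly log-concave distributions, Ann. Probab. 49 (2021).

\bibitem{Gr} G.~Grimmett, The Random-Cluster Model, Springer, 2006.

\bibitem{GW} G.~Grimmett and S.~Winkler, Negative association in uniform forests and connected graphs, Random Structures Algorithms 24 (2004).

\bibitem{HJL} O.~H\"aggstr\"om, J.~Jonasson, and R.~Lyons, Coupling and Bernoullicity in random-cluster and Potts models, Bernoulli 8 (2002).

\bibitem{HH} N.~Halberstam and T.~Hutchcroft, Uniqueness of the infinite tree in low-dimensional random forests, Probab. Math. Phys. 5 (2024).

\bibitem{Le} T.~Lebl\'e, DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP, arXiv:2410.04958.

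\bibitem{LS} R.~Lyons and J.~E.~Steif, Stationary determinantal processes: phase multiplicity, Bernoullicity, entropy, and domination, Duke Math. J. 120 (2003).

\bibitem{Ma} K.~Marton, Bounding $\dbar$-distance by informational divergence: a method to prove measure concentration, Ann. Probab. 24 (1996).

\bibitem{MS} K.~Marton and P.~C.~Shields, The positive-divergence and blowing-up properties, Israel J. Math. 86 (1994).

\bibitem{Op} I.~Oppenheim, Local spectral expansion approach to high dimensional expanders, Part I: descent of spectral gaps, Discrete Comput. Geom. 59 (2018).

\bibitem{OW} D.~S.~Ornstein and B.~Weiss, Entropy and isomorphism theorems for actions of amenable groups, J. Analyse Math. 48 (1987).

\bibitem{Os} S.~Osada, Isomorphisms between determinantal point processes with translation invariant kernels and Poisson point processes, arXiv:1909.06973.

\bibitem{Sc} I.~J.~Schoenberg, Metric spaces and positive definite functions, Trans. Amer. Math. Soc. 44 (1938).

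\bibitem{St} J.~E.~Steif, Space-time Bernoullicity of the lower and upper stationary processes for attractive spin systems, Ann. Probab. 19 (1991).

\end{thebibliography}

\end{document}
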